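\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\La}{\Lambda}
\newcommand{\pc}{p_{c,\mathrm{even}}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\Inf}{Inf}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Eulerian percolation on $\Z^d$]{When does Eulerian percolation on $\Z^d$ percolate?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eulerian percolation is Bernoulli bond percolation conditioned on all degrees being even. For $p\le 1/2$ it is the loop $O(1)$ model. We prove that on $\Z^d$, $d\ge2$, it has an infinite cluster if and only if $p>\frac12(1-e^{-2\beta_c})$, where $\beta_c$ is the critical point of the Ising model. For $d=2$, this settles the case left open by Garet, Marchand and Marcovici. For $d\ge3$, it proves a conjecture of Hansen, Kj\ae r and Klausen and answers a question of Duminil-Copin on the single random current.
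\end{abstract}

\maketitle

\section{Introduction}

Open each edge of a finite graph independently with probability $p$, and condition on every vertex having even degree. This is Eulerian, or even, percolation. Let $\mu_p$ be the corresponding measure on $\Z^d$, defined in Section~\ref{sec:measures}. For $p\le1/2$, it is the loop $O(1)$ model with edge weight $p/(1-p)$. For $p>1/2$, it is the complement of $\mu_{1-p}$. We study the event $\C$ that some open cluster is infinite. With $\beta_c(d)$ the critical inverse temperature of the Ising model on $\Z^d$, set
$$\pc=\pc(d)=\tfrac12\big(1-e^{-2\beta_c(d)}\big),\qquad\text{so that}\qquad \frac{\pc}{1-\pc}=\tanh\beta_c(d).$$
Our main result is the whole phase diagram, in every dimension.

\begin{theorem}\label{thm:main}
Let $d\ge2$. Then
\begin{itemize}
\item $\mu_p(\C)=0$ for every $p\in[0,\pc]$,
\item $\mu_p(\C)=1$ for every $p\in(\pc,1]$.
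\end{itemize}
\end{theorem}

The first item follows from known results on FK percolation. The second one answers two open questions.

\medskip
1. In the plane, $\pc=1-1/\sqrt2$, and $\mu_p$ is the law of the contours of an Ising model on the dual lattice. Garet, Marchand and Marcovici \cite{GMM} stated Theorem~\ref{thm:main} for $d=2$ and $p\ne1-\pc$, and conjectured it for $p=1-\pc$, which is the antiferromagnetic critical point. In the 2016 version of their paper, the proof for $1-\pc<p<3/4$ is only sketched. We cover all $p\ge1-\pc$ by a Peierls argument, and we rely on \cite{GMM} for $\pc<p<1-\pc$.

\medskip
2. For $d\ge3$, Hansen, Kj\ae r and Klausen \cite{HKK} proved that the loop $O(1)$ model percolates for $p$ close to $1/2$. For $\pc<p\le1/2$, they showed that the origin is connected to distance $n$ with probability at least $c/n$, and they conjectured that $\pc$ is the percolation threshold. Hansen and Klausen \cite{HK} later proved uniqueness of the Gibbs measure and exponential mixing in that range. Theorem~\ref{thm:main} proves the conjecture. It also answers Question~1 of Duminil-Copin \cite{DC}:

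\begin{corollary}\label{cor:current}
Let $d\ge2$. The trace of the sourceless single random current on $\Z^d$ at inverse temperature $\beta$ has an infinite cluster almost surely if $\beta>\beta_c$, and almost surely none if $\beta\le\beta_c$.
\end{corollary}

The table shows where each range is treated.
$$
\begin{array}{|c|c|c|c|}
\hline
p & [0,\pc] & (\pc,1-\pc) & [1-\pc,1]\\
\hline
\mu_p(\C) & 0 & 1 & 1\\
\hline
d=2 & \text{Lemma \ref{lem:low}} & \text{\cite{GMM}} & \text{Lemma \ref{lem:plane}}\\
\hline
d\ge3 & \text{Lemma \ref{lem:low}} & \text{Lemma \ref{lem:middle}} & \text{Lemma \ref{lem:high}}\\
\hline
\end{array}
$$

\medskip
Most of the work concerns the middle range for $d\ge3$. The model has no FKG inequality and is not stochastically monotone in $p$ (Section~\ref{sec:mono}). We therefore keep $p$ fixed and construct, in Section~\ref{sec:family}, measures $\nu_s$ on even configurations, with $\nu_0=\mu_p$, whose connectivity decreases with $s$. Local moves that preserve parities and increase connectivity were already used in \cite{GMM}. The XOR trick of \cite{CGHP,HKK} shows that no $\nu_s$ has exponentially decaying connectivities. It is then enough to prove that the phase transition in $s$ is sharp.

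For this we use the OSSS inequality \cite{OSSS}, following Duminil-Copin, Raoufi and Tassion \cite{DRT}. We compare influences with the derivative in $s$ in the manner of Aizenman and Grimmett \cite{AG}, through a bridging lemma inspired by \cite{DGRS}. The comparison requires writing $\mu_p$ as a function of independent variables whose range of influence is short \emph{even conditionally on the resulting configuration}. This is the main new step (Section~\ref{sec:osss}): we reach $\mu_p$ from $\mu_{1/2}$ by running a block dynamics for a finite time. The construction can be seen as a classical analogue of quasi-adiabatic continuation \cite{HW}.

\section{Eulerian percolation probability measures}\label{sec:measures}

We write $|x|$ for the sup norm, which we use for distances and diameters, $\La_r(x)=\{y\in\Z^d:|y-x|\le r\}$, $\La_r=\La_r(0)$ and $S_r=\{x:|x|=r\}$. The set of edges with both ends in $V$ is $E(V)$. A configuration $\eta$ is identified with its set of open edges, and $\partial\eta$ is its set of vertices of odd degree. It is \emph{even} if $\partial\eta=\varnothing$. Sums of configurations are symmetric differences. A finite graph has a subgraph $\eta$ with $\partial\eta=T$ if and only if each of its components contains an even number of points of $T$.

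For a box $\La$ and a set $T\subset\La$ of even size, $\mu^T_{\La,p}$ is Bernoulli percolation on $E(\La)$ conditioned on $\partial\eta=T$.

\subsection*{The coupling with FK percolation}
Let $p\le1/2$. We denote by $\phi^\xi_V$ the random-cluster measure on $E(V)$ with cluster weight $2$, \emph{edge parameter $2p$} and boundary condition $\xi$ ($0$ for free, $1$ for wired), and by $\phi$ the free measure on $\Z^d$. Its critical point is $p=\pc$. We refer to \cite{Gri} for the Markov property, the FKG inequality and the comparison inequalities.

Let $\mathcal F_T$ be the increasing event that $T=\partial\eta$ for some $\eta\subset\omega$. The following coupling is due to Grimmett and Janson \cite{GJ} for $T=\varnothing$; see \cite{ADTW,HK} for general $T$.
\begin{enumerate}
\item[(C)] If $\omega\sim\phi^0_\La(\cdot\,|\,\mathcal F_T)$ and $\eta$ is uniform among the subgraphs of $\omega$ with $\partial\eta=T$, then $\eta\sim\mu^T_{\La,p}$. Given $\eta$, the other edges belong to $\omega$ independently with probability $p/(1-p)$.
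\end{enumerate}
Let $H_n(\omega)$ be the group of traces on $E(\La_n)$ of the finite even subgraphs of $\omega$. The measures $\phi^0_{\La_N}$ increase to $\phi$. Hence $\mu^\varnothing_{\La_N,p}$ converges to a measure $\mu_p$, which is the law of $\eta$ in the following coupling:
\begin{equation}\label{eq:coupling}
\omega\sim\phi,\quad\text{and given $\omega$, each $\eta\cap E(\La_n)$ is uniform on }H_n(\omega).
\end{equation}
In particular $\eta\subset\omega$, and the conditional law of $\eta$ is unchanged if we add to it a finite even subgraph of $\omega$.

For $p>1/2$, we define $\mu_p$ as the image of $\mu_{1-p}$ under complementation. This preserves evenness, because $\Z^d$ has even degree. Every $\mu_p$ is invariant under the automorphisms of $\Z^d$. For $0<p<1$ it has the \emph{Gibbs property}: given the edges off $E(\La)$, the configuration in a box $\La$ has law $\mu^T_{\La,p}$, where $T=\partial(\eta\setminus E(\La))=\partial(\eta\cap E(\La))$. For $d=2$, it is thus the unique Eulerian percolation measure of \cite[Theorem 1.1]{GMM}.

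\subsection*{Mixing}
In the rest of this section, $d\ge3$, $p_0\in(\pc,1/2]$ is fixed, and constants depend only on $d$ and $p_0$. We prove a variant of the mixing theorem of \cite{HK}, along the same lines. We need it with a thin buffer and uniformly in $p$. We use two results on FK percolation.
\begin{enumerate}
\item[(F1)] (Bodineau \cite{Bod}; see also \cite{Sev}.) There are $L\ge1$ and $\delta>0$ such that, for $p\in[p_0,1/2]$ and $N\ge L$, any two vertices of $S=\{-N,\dots,N\}^2\times\{-L,\dots,L\}^{d-2}$ are connected with $\phi^0_S$-probability at least $\delta$.
\item[(F2)] (Duminil-Copin, Goswami and Raoufi \cite[Proposition 1.5]{DGR}.) For each $p\in(\pc,1/2]$, the nonincreasing function
$$\Delta_p(r)=\max_{e\ni0}\big(\phi^1_{\La_r}(e\text{ open})-\phi^0_{\La_r}(e\text{ open})\big)$$
decays faster than any power of $r$.
\end{enumerate}

For $1\le a<b$, let $\mathbb A(a,b)=\{x:a\le|x|\le b\}$. Let $\U(a,b)$ be the event that at most one cluster of $\omega\cap E(\mathbb A(a,b))$ meets both $S_a$ and $S_b$. The next proof is the classical exploration by layers, as in \cite{Pis}.

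\begin{lemma}\label{lem:unique}
Let $p\in[p_0,1/2]$. Let $\P$ be either $\phi$, or $\phi^\xi_{\La_N}$ conditioned on an increasing event, with $N\ge b$. Then $\P(\U(a,b)^c)\le Cb^{2d}e^{-c(b-a)}$.
\end{lemma}

\begin{proof}
Starting from $S_a$, cut the annulus into consecutive shells $B_1,B_2,\dots$, each made of $2L+1$ spheres. Two points of a shell $B$ are linked by a chain of at most $3d$ isometric copies, inside $B$, of a slab as in (F1). By FKG, they are connected with $\phi^0_B$-probability at least $\delta^{3d}$. By FKG again, the law under $\P$ of the edges of $E(B)$, given all other edges, dominates $\phi^0_B$.

Fix $u,v\in S_a$. Reveal the edges of the annulus that have an end in $B_1\cup\dots\cup B_j$. Let $D_j$ be the event that these edges connect both $u$ and $v$ to $B_{j+1}$, but not to each other. Then $D_{j+1}\subset D_j$, and the previous paragraph gives $\P(D_{j+1}\,|\,D_j)\le1-\delta^{3d}$. If $u$ and $v$ lie in distinct crossing clusters, then $D_j$ occurs whenever $B_{j+1}\subset\mathbb A(a,b)$. We conclude by summing over $u$ and $v$.
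\end{proof}

The uniformity in $p$ comes from a squaring argument, similar to that of \cite{MO}.

\begin{lemma}\label{lem:FKmix}
For $p\in[p_0,1/2]$ and $r\ge1$, we have $\Delta_p(r)\le C\exp(-r^{0.62})$.
\end{lemma}

\begin{proof}
Let $r\ge2$ and take an increasing coupling $(\omega^0,\omega^1)$ of $\phi^0_{\La_{3r}}$ and $\phi^1_{\La_{3r}}$. The two configurations differ on $E(\La_{2r})$ with probability at most $Cr^d\Delta_p(r)$. If they agree there and $\U(r+1,2r)$ holds, they induce the same boundary condition on $\La_r$. The Markov property and Lemma~\ref{lem:unique} then give
$$\Delta_p(3r)\le C_1r^{2d}\,\Delta_p(r)\big(\Delta_p(r)+e^{-c_1r}\big).$$
So $v_p(r)=(C_1+1)(3r)^{2d}(\Delta_p(r)+e^{-c_1r})$ satisfies $v_p(3r)\le v_p(r)^2$. By (F2), for each $p$ there is $r_0\ge2$ with $v_p(r_0)<1/2$. By continuity, the same holds in a neighbourhood of $p$, and there $\Delta_p(3^kr_0)\le2^{-2^k}$ for all $k$. The lemma follows by compactness, since $\log2/\log3>0.62$.
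\end{proof}

\begin{lemma}\label{lem:mix}
Let $p\in[p_0,1-p_0]$, $n,m\ge1$, and let $T\subset S_{n+m}$ have even size. The restrictions of $\mu^T_{\La_{n+m},p}$ and $\mu_p$ to $E(\La_n)$ are at total variation distance at most $C(n+m)^{2d}\exp(-m^{3/5})$.
\end{lemma}

\begin{proof}
We begin with a remark on parities.
\begin{enumerate}
\item[(P)] Suppose that $\U(a,b)$ holds. Let $T'=\partial\gamma$ with $\gamma\subset\omega$ finite. Suppose that either $T'\subset S_b$ and $\gamma$ lies in $\La_b$, or $T'\subset S_a$ and $\gamma$ lies in $\{|x|\ge a\}$. Then $T'=\partial\gamma'$ for some $\gamma'\subset\omega\cap E(\mathbb A(a,b))$.
\end{enumerate}
Indeed, a non-crossing cluster of the annulus that meets $T'$ is a whole cluster of $\omega$ restricted to $\La_b$, resp.\ to $\{|x|\ge a\}$. So it contains an even number of points of $T'$. Since $|T'|$ is even, so does the crossing cluster, if there is one.

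Taking complements and increasing $n$ by at most $2$, we may assume that $p\le1/2$ and $m=3k$, with $k\ge2$. Take $(\omega,\eta)$ as in (C). By (P), on the event $\U(n+2k+1,n+3k)$, the event $\mathcal F_T$ depends only on the edges of this annulus, and $T=\partial\eta_0$ for an open subgraph $\eta_0$ of it. On this event, two facts follow.
\begin{itemize}
\item Given $\omega$, the graph $\eta\sd\eta_0$ is a uniform even subgraph of $\omega$. So $\eta\cap E(\La_n)$ is uniform on $H_n(\omega)$.
\item Given the edges off $E(\La_{n+2k})$, the rest of $\omega$ has law $\phi^\xi_{\La_{n+2k}}$ for some $\xi$. On $E(\La_{n+k})$, this law is within $C(n+m)^d\Delta_p(k)$ of $\phi$.
\end{itemize}
Finally, on $\U(n+1,n+k)$, we have $H_n(\omega)=H_n(\omega\cap E(\La_{n+k}))$. To see this, take a finite even subgraph of $\omega$, keep its edges with an end in $\La_n$, and use (P) to replace the others by edges of $\mathbb A(n+1,n+k)$. We conclude with \eqref{eq:coupling} and Lemmas~\ref{lem:unique} and~\ref{lem:FKmix}.
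\end{proof}

Together with the Gibbs property, this shows that $\mu_p$ is mixing, hence ergodic, for $d\ge3$ and $\pc<p<1-\pc$.

\section{A family of less connected measures}\label{sec:family}

In this section and the next, $d\ge3$ and $p\in(\pc,1-\pc)$ are fixed. We set $p_0=\min(p,1-p)$. Constants depend only on $d$ and $p$.

\subsection*{Construction}
A \emph{block} is a box $Q_x=\La_1(x)$. A configuration on $E(Q_x)$ is \emph{full} if it connects all the vertices of $Q_x$. The use of two disjoint spanning subgraphs in the next proof is classical; see \cite{Cat}.

\begin{lemma}\label{lem:full}
For every $T\subset Q_0$ of even size, some full configuration $\eta$ satisfies $\partial\eta=T$.
\end{lemma}

\begin{proof}
It suffices to split $E(Q_0)$ into two connected spanning subgraphs $G_1$ and $G_2$. We can then add to $G_1$ a subgraph $\gamma$ of $G_2$ with $\partial\gamma=T\sd\partial G_1$.

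Let $d=3$. Each of the three horizontal layers consists of an $8$-cycle and four spokes. Write the $8$-cycle as the union of two perfect matchings $M$ and $M'$, and let $u,u'$ be two opposite corners. Put in $G_1$:
\begin{itemize}
\item the spokes and $M$ in the bottom layer, and the spokes and $M'$ in the top layer;
\item the $8$-cycle and one spoke in the middle layer;
\item the lower vertical edge at $u$ and the upper vertical edge at $u'$.
\end{itemize}
This graph is connected and spanning. In its complement $G_2$, seven of the nine vertical columns are intact. The matchings join the six outer ones into two groups of three, and the three remaining spokes join both groups to the central column. Each piece of the columns at $u$ and $u'$ is matched, in the top or bottom layer, to an intact column. So $G_2$ is connected and spanning too.

To pass from dimension $d$ to $d+1$, stack three copies and give each subgraph at least one edge between consecutive copies.
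\end{proof}

Let $\kappa_T=\mu^T_{Q_0,p}$, and let $\kappa_T^+$ be $\kappa_T$ conditioned on being full. Set $s_0=\frac12\min_T\kappa_T(\text{full})>0$. For $s\in[0,s_0]$, define the probability measure
$$\kappa_{T,s}=\kappa_T+s(\kappa_T-\kappa_T^+).$$
It satisfies
\begin{equation}\label{eq:kappa}
\tfrac12\kappa_T\le\kappa_{T,s}\le2\kappa_T,\qquad \frac{d}{ds}\kappa_{T,s}=\frac{\kappa_{T,s}-\kappa_T^+}{1+s}.
\end{equation}
We use the same notation in every block.

Give each vertex $x$ two \emph{auxiliary variables}, a fair bit $\varepsilon_x$ and a uniform variable, all independent. Call $x$ \emph{active} if $\varepsilon_x=1$ and $\varepsilon_y=0$ for $0<|y-x|\le2$. The blocks of active vertices are disjoint. Take an independent $\eta\sim\mu_p$. For each active $x$, use its uniform variable to replace $\eta\cap E(Q_x)$ by a sample of $\kappa_{T,s}$, where $T=\partial(\eta\cap E(Q_x))$. Call the result $\zeta$, and its law $\nu_s$.

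The configuration $\zeta$ is even, $\nu_s$ is invariant under the automorphisms of $\Z^d$, and $\nu_0=\mu_p$ by the Gibbs property. The edges of $\zeta$ at $v$ are determined by $\eta\cap E(\La_2(v))$ and the auxiliary variables in $\La_3(v)$.

Let $A_n=\{0\lr S_n\}$ and $\theta_n(s)=\nu_s(A_n)$, with $\theta_0=1$. For fixed $n\ge1$ and $s$, set
$$\Piv(x,r)=\{\zeta\notin A_n,\ \zeta\cup E(\La_r(x))\in A_n\},\qquad J_r=\sum_x\nu_s(\Piv(x,r)).$$
All the estimates below are uniform in $n$ and in $s\in[0,s_0]$.

\begin{lemma}\label{lem:basic}\leavevmode
\begin{enumerate}
\item[(i)] If $\gamma$ is an even subgraph of a block, then $\nu_s(\zeta\sd\gamma\in\cdot)\le C\nu_s$.
\item[(ii)] $-\theta_n'(s)\ge cJ_1$.
\item[(iii)] For $w\ge1$ and $m\ge6$, the law of $\zeta\cap E(\La_w)$ given the edges of $\zeta$ off $E(\La_{w+m})$ is within $C(w+m)^{2d}\exp(-m^{3/5})$ of its unconditional law.
\end{enumerate}
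\end{lemma}

\begin{proof}
Let $\nu^X$ be the law of $\zeta$ given that the active set is $X$. Suppose that $Q_y$ is disjoint from the blocks of $X$. Under $\nu^X$, the conditional law in $Q_y$ given the other edges is then still $\kappa_T$. By \eqref{eq:kappa}, $\nu^{X\cup\{y\}}$ has a density in $[1/2,2]$ with respect to $\nu^X$. Hence changing $X$ at $k$ vertices changes $\nu^X$ by a factor at most $2^k$.

For (i), remove from $X$ the boundedly many blocks that meet the given one, and use the Gibbs property.

For (ii), note that the blocks are resampled independently given $\eta$ and $X$. Moreover, if $\zeta$ is full in $Q_x$, then it has the same clusters as $\zeta\cup E(Q_x)$. So \eqref{eq:kappa} gives
$$-\theta_n'(s)=\frac1{1+s}\sum_x\P\big(x\text{ is active},\ \zeta\in\Piv(x,1)\big).$$
We can make $x$ active by changing the bits in $\La_2(x)$, and this changes $X$ only in $\La_4(x)$. Each term is therefore at least $c\,\nu_s(\Piv(x,1))$.

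For (iii), condition on $\eta$ off $E(\La_{w+m-2})$ and on the auxiliary variables off $\La_{w+3}$. This determines $\zeta$ off $E(\La_{w+m})$. Then apply Lemma~\ref{lem:mix} to $\eta\cap E(\La_{w+2})$.
\end{proof}

\subsection*{Long connections}
The XOR trick survives the resampling, because parities are preserved.

\begin{lemma}\label{lem:xor}
For each large $w$ and each $s$, there are $u,v\in\La_w$ with $u_1=-w$ and $v_1=w$ such that $\nu_s(u\lr v\text{ in }\La_w)\ge cw^{-3d}$. In particular, $\theta_w(s)\ge cw^{-3d}$.
\end{lemma}

\begin{proof}
Let $N=2w+2$, and let $F$ be the set of edges $\{x,x+e_2\}$ with $x_1>0$ and $x_2=0$. A finite even graph contained in one of the four half-spaces $\{\pm x_1>0\}$, $\{\pm x_2>0\}$ has an even number of edges in $F$.

Couple $\eta$, or its complement if $p>1/2$, with $\omega$ as in \eqref{eq:coupling}. Consider the slab $[N,3N]\times[-N,N]\times[-L,L]^{d-2}$ and its images under the quarter turns of the first two coordinates. By (F1) and FKG, with probability at least $\delta^4$, each of these four slabs contains a path of $\omega$ between the two points of the form $(\pm N,\pm N,0,\dots,0)$ that lie in it. On this event, choose such paths as a function of $\omega$, and let $\gamma$ be their sum. It is an even subgraph of $\omega$. The first path has an odd number of edges in $F$ and the others have none, so $|\gamma\cap F|$ is odd. Off this event, let $\gamma=\varnothing$.

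The configuration $\eta'=\eta\sd\gamma$ has law $\mu_p$. Build $\zeta$ and $\zeta'$ from $\eta$ and $\eta'$ with the same auxiliary variables, and let $\Xi=\zeta\sd\zeta'$. Then $\Xi$ is the sum of $\gamma$ and of even subgraphs of blocks that meet $\gamma$. Suppose that $\gamma\ne\varnothing$. Then $|\Xi\cap F|$ is odd, and every vertex $x$ of $\Xi$ satisfies $|x|\le3N+2$ and $\max(|x_1|,|x_2|)\ge2w$.

The clusters of $\zeta$ and of $\zeta'$ that contain no vertex of $\Xi$ are the same. Hence $\Xi$ is the sum of the clusters of $\zeta$ and of $\zeta'$ that contain a vertex of $\Xi$. If all these clusters had diameter less than $2w$, each would be a finite even graph in one of the four half-spaces, and $|\Xi\cap F|$ would be even. Thus, with $\nu_s$-probability at least $\delta^4/2$, some open path of diameter at least $2w$ starts in $\La_{3N+2}$.

Stop this path when its diameter reaches $2w$. It then lies in a translate of $\La_w$ and meets two opposite faces of it. There are at most $Cw^d$ choices for the translate and $Cw^{2d-2}$ for the two points on the faces. A union bound and the symmetries of $\nu_s$ finish the proof.
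\end{proof}

\subsection*{From pivotal boxes to pivotal blocks}

\begin{lemma}\label{lem:bridge}
For $r\ge2$, we have $J_r\le\exp(C\sqrt r\log^2r)\,J_1$.
\end{lemma}

\begin{proof}
Since $J_r$ is nondecreasing in $r$, we may assume that $r$ is large. Let $w=\lceil\sqrt r\rceil$, $m=\lceil\log^2r\rceil$ and $W=w+m$. Take $u,v$ from Lemma~\ref{lem:xor}. Since $m^{3/5}\gg\log r$, Lemma~\ref{lem:basic}(iii) gives
\begin{equation}\label{eq:cross}
\nu_s\big(u\lr v\text{ in }\La_w\ \big|\ \zeta\text{ off }E(\La_W)\big)\ge cw^{-3d}.
\end{equation}
Let $K_0$ be the cluster of $0$, and let $K_1$ be the set of vertices connected to $\{|y|\ge n\}$. The event $\Piv(x,r)$ says that $K_0$ and $K_1$ are disjoint and that both meet $\La_r(x)$.

\medskip
1. We first find a corridor free of $K_0$ and $K_1$. Let $\Gamma(y,y')$ be the path from $y$ to $y'$ that adjusts the coordinates one after the other. It has at most $d$ straight segments. On $\Piv(x,r)$, take $y\in K_0$ and $y'\in K_1$ in $\La_r(x)$. Let $b$ be the first vertex of $\Gamma(y,y')$ within distance $W$ of $K_1$. Let $a$ be the last vertex, up to $b$, within distance $W$ of $K_0$.

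This shows that $\Piv(x,r)$ is covered by at most $Cr^{4d}$ events $D$, indexed by $a,b\in\La_r(x)$, $a'\in\La_W(a)$ and $b'\in\La_W(b)$. The event $D$ requires that
\begin{itemize}
\item $K_0\cap K_1=\varnothing$, $a'\in K_0$ and $b'\in K_1$;
\item $\La_W(z)$ avoids $K_0\cup K_1$ for every interior vertex $z$ of $\Gamma(a,b)$.
\end{itemize}
Fix such an event $D$.

\medskip
2. We now cross most of the corridor. On each segment of $\Gamma(a,b)$, place as many points as possible with spacing $2W+1$, staying at distance at least $2W+1$ from the two ends. Call these points $z_1,\dots,z_k$, in order. Then $k\le d\sqrt r$, and the boxes $\La_W(z_i)$ are disjoint.

Let $F_i=\{u_i\lr v_i\text{ in }\La_w(z_i)\}$ be an isometric copy of the event in \eqref{eq:cross}, oriented along the segment. Choose consecutive copies on a segment to be mirror images of each other, so that $v_i$ and $u_{i+1}$ are at graph distance $2m+1$.

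Changing the edges of a box that avoids $K_0\cup K_1$ changes neither $K_0$ nor $K_1$. Hence $D$ does not depend on the edges of $E(\La_W(z_i))$. Applying \eqref{eq:cross} in each box in turn, we get
\begin{equation}\label{eq:corridor}
\nu_s(D\cap F_1\cap\dots\cap F_k)\ge(cw^{-3d})^k\,\nu_s(D).
\end{equation}

\medskip
3. It remains to close the gaps. Fix shortest lattice paths from $a'$ to $u_1$, from each $v_i$ to $u_{i+1}$, and from $v_k$ to $b'$ (from $a'$ to $b'$ if $k=0$). List their vertices as $y_1,\dots,y_M$. They lie in $\La_{2r}(x)$, and
$$M\le C(km+W)\le C\sqrt r\log^2r.$$
Let $\Phi_y$ be the map that replaces $\zeta\cap E(Q_y)$ by a fixed full configuration with the same odd vertices; it exists by Lemma~\ref{lem:full}. This map destroys no connection between vertices, and it connects $y$ to its neighbours. By Lemma~\ref{lem:basic}(i), $\nu_s\circ\Phi_y^{-1}\le C\nu_s$.

Start from $\zeta\in D\cap F_1\cap\dots\cap F_k$, and apply $\Phi_{y_1},\dots,\Phi_{y_M}$ in turn. The initial configuration is not in $A_n$, and the final one is. So for some $j$, the configuration obtained after $j-1$ steps lies in $\Piv(y_j,1)$. Therefore
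$$\nu_s(D\cap F_1\cap\dots\cap F_k)\le MC^M\sum_{y\in\La_{2r}(x)}\nu_s(\Piv(y,1)).$$
Combine this with \eqref{eq:corridor}, and sum over $D$ and $x$.
\end{proof}

\section{A differential inequality}\label{sec:osss}

Set $\Sigma_n=\theta_0+\dots+\theta_{n-1}$. This section proves the following.

\begin{lemma}\label{lem:diff}
For $n\ge1$ and $s\in[0,s_0]$,
$$-\theta_n'(s)\ge c\,\frac n{\Sigma_n(s)}\,\theta_n(s)\big(1-\theta_n(s)\big).$$
\end{lemma}

We work on the torus $\mathbb T=(\Z/(2N+1)\Z)^d$, with $N\ge n+3$, and let $N\to\infty$ at the end. No constant depends on $N$. For $r<N$, the boxes $\La_r(x)$ are ordinary boxes, while $\La_N(x)=\mathbb T$.

\subsection*{A dynamics that changes the parameter}
Let $\Omega$ be the set of sums of plaquettes of $\mathbb T$, a plaquette being the set of four edges of a unit square. Define $\tau\ge0$ by $e^{-\tau}=p_0/(1-p_0)$. For $t\in[0,\tau]$, let $\pi_t$ be the probability measure on $\Omega$ proportional to $e^{-t|\eta|}$.

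Under $\pi_0$, the configuration is a sum of plaquettes with independent fair coefficients. Every even subgraph of a box is a sum of plaquettes. So in boxes of radius $r<N$, the measure $\pi_t$ has the Gibbs property, with a parameter in $[p_0,1/2]$. By Lemma~\ref{lem:mix}, $\pi_\tau$ converges locally to $\mu_{p_0}$ as $N\to\infty$.

Let $h_x(\eta)$ be $-\frac12$ times the degree of $x$ in $\eta$, and set
$$h^t_{x,r}=\pi_t\big(h_x\,\big|\,\eta\text{ off }E(\La_r(x))\big),\qquad g^t_{x,r}=h^t_{x,r-1}-h^t_{x,r}\quad(1\le r\le N).$$
We have $h^t_{x,0}=h_x$, $h^t_{x,N}=\pi_t(h_x)$ and $\sum_xh_x=-|\eta|$. Hence
\begin{equation}\label{eq:telescope}
\frac d{dt}\pi_t(\eta)=\pi_t(\eta)\sum_{x}\sum_{r=1}^Ng^t_{x,r}(\eta).
\end{equation}
The function $g^t_{x,r}$ has conditional mean zero given the edges off $E(\La_r(x))$. By the Gibbs property, it depends only on $\eta\cap E(\La_r(x))$. It is bounded by the oscillation of $h^t_{x,r-1}$. So Lemma~\ref{lem:mix} gives, for a suitable constant $C_0$,
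$$|g^t_{x,r}|\le a_r:=C_0\exp(-\tfrac12r^{3/5}).$$
We can therefore define a Markov kernel by
$$P^t_{x,r}(\eta,\eta')=\pi_t\big(\eta'\,\big|\,\eta\text{ off }E(\La_r(x))\big)\Big(1+\frac{g^t_{x,r}(\eta')}{a_r}\Big).$$
This kernel reads and modifies only the edges of $E(\La_r(x))$, and
\begin{equation}\label{eq:kernel}
\pi_tP^t_{x,r}=\big(1+g^t_{x,r}/a_r\big)\pi_t\le2\pi_t.
\end{equation}

Let $\Pi_{x,r}$, for $x\in\mathbb T$ and $1\le r\le N$, be independent Poisson processes of rate $a_r$ on $[0,\tau]$. Their points, called \emph{rings}, carry independent uniform marks. Start from $\eta_0\sim\pi_0$. At a ring of $\Pi_{x,r}$ at time $t$, use its mark to apply $P^t_{x,r}$. By \eqref{eq:telescope} and \eqref{eq:kernel},
$$\frac d{dt}\pi_t=\sum_{x,r}a_r\big(\pi_tP^t_{x,r}-\pi_t\big).$$
This is the forward equation of our finite Markov chain $(\eta_t)$. So the chain carries $\pi_t$ to $\pi_{t'}$ between any two times $t<t'$, and $\eta_\tau\sim\pi_\tau$.

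Build $\zeta$ as in Section~\ref{sec:family} from $\eta_\tau$, or from its complement if $p>1/2$. The law of $\zeta$ is translation invariant, and it converges locally to $\nu_s$ as $N\to\infty$.

\subsection*{The range of influence}
A \emph{chain} is a sequence of rings, with increasing times, whose consecutive boxes $\La_{r_1}(x_1),\dots,\La_{r_k}(x_k)$ intersect. Its \emph{width} is $2(r_1+\dots+r_k)$. For $0\le r\le N$, let $R_{x,r}$ be the largest width of a chain whose first box meets $\La_{r+1}(x)$, or $0$ if there is none. The point of the next lemma is the factor $\P(H)$.

\begin{lemma}\label{lem:range}
For every event $H$ determined by $\zeta$ and every $\rho\ge0$,
$$\P(H,\ R_{x,r}\ge\rho)\le C(r+1)^d\exp(-c\rho^{3/5})\,\P(H).$$
\end{lemma}

\begin{proof}
Add to the process $k$ rings with prescribed boxes and times, and with independent marks. By \eqref{eq:kernel}, each of them multiplies by at most $2$ the upper bound on the density of the current law with respect to $\pi_t$. The evolution between them preserves such a bound. So the final law is at most $2^k\pi_\tau$, and $H$ has probability at most $2^k\P(H)$.

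Let $\rho>0$ and fix a vertex $y$. Given $r_1,\dots,r_k$, there are at most $\prod_i(2r_i+1)^{2d}$ sequences of consecutively intersecting boxes whose first box contains $y$. If the width is at least $\rho$, then $\sum_ir_i^{3/5}\ge(\rho/2)^{3/5}$. We apply the multivariate Mecke formula \cite[Theorem 4.4]{LP}. The expectation of $\mathbf 1_H$ times the number of chains of width at least $\rho$ whose first box contains $y$ is at most
$$\P(H)\,e^{-\frac14(\rho/2)^{3/5}}\sum_{k\ge1}\frac{(2\tau)^k}{k!}\Big(\sum_{j\ge1}a_j(2j+1)^{2d}e^{\frac14j^{3/5}}\Big)^k.$$
The series converges. It remains to sum over $y\in\La_{r+1}(x)$.
\end{proof}

\subsection*{Proof of Lemma \ref{lem:diff}}
We use the OSSS inequality \cite{OSSS}; see \cite{DRTv} for general product spaces. Let $f$ be a $\{0,1\}$-valued function of finitely many independent variables $U=(U_i)$. Consider an algorithm that determines $f$ by querying variables one at a time. Then
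$$\operatorname{Var}(f)\le\sum_i\delta_i\Inf_i,$$
where $\delta_i$ is the probability that $U_i$ is queried, and $\Inf_i$ is the probability that $f$ changes when $U_i$ is resampled.

Take $f=\mathbf 1_{\{\zeta\in A_n\}}$. For $r\ge1$, let $U_{x,r}=\Pi_{x,r}$. Let $U_{x,0}$ consist of the auxiliary variables at $x$ and of the coefficients in $\eta_0$ of the plaquettes whose lowest corner is $x$. Until the last step, $\theta_j$, $\Sigma_n$ and $J_r$ refer to the torus.

\medskip
1. \emph{Influences.} Let $U'$ be obtained by resampling $U_{x,r}$. A difference between the two dynamics is created inside $\La_{r+1}(x)$, and it spreads only along chains of common rings. So $\zeta(U)$ and $\zeta(U')$ agree off $E(\La_{r+R+3}(x))$, where $R=R_{x,r}(U)$. By symmetry, $\Inf_{x,r}=2\P(f(U)=0,f(U')=1)$, and on this event $\zeta(U)\in\Piv(x,r+R+3)$.

If $r\ge1$, this event also requires that $\Pi_{x,r}$ or its resampled copy be nonempty. The first possibility implies $R\ge r$. The second is independent of $U$ and has probability at most $\tau a_r$. Thus, for all $r\ge0$, Lemma~\ref{lem:range} gives
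$$\Inf_{x,r}\le C(r+1)^d\sum_{\rho\ge0}\big(\mathbf 1_{\{\rho\ge r\}}+a_r\big)e^{-c\rho^{3/5}}\,\P\big(\zeta\in\Piv(x,r+\rho+3)\big).$$
Summing, and decreasing $c$, we get
\begin{equation}\label{eq:inf}
\sum_{x,r}(r+1)^{2d}\Inf_{x,r}\le C\sum_{\ell\ge3}e^{-c\ell^{3/5}}J_\ell.
\end{equation}

\medskip
2. \emph{Revealments.} For $1\le k\le n$, the $k$-th algorithm explores the clusters of $S_k$ in $\zeta\cap E(\La_n)$. This determines $f$. For each vertex $v$ that it finds, including those of $S_k$, it needs the edges of $\zeta$ at $v$. So it queries $U_{y,0}$ for $y\in\La_3(v)$, and it computes $\eta_\tau$ on $E(\La_2(v))$ by going backwards in time.

To compute the state of an edge at a given time, it queries the processes $\Pi_{x,r}$ whose box contains the edge, and finds the last ring among them before that time. It then computes recursively the edges of the box of that ring just before the ring. If there is no such ring, it queries the coefficients of the plaquettes containing the edge.

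Hence $U_{x,r}$ is queried only if some $v\in\La_n$ with $|v-x|\le r+R_{x,r}+3$ is connected to $S_k$. For a given $v\in\La_n$, this connection has probability at most $\theta_{||v|-k|}$, and $\sum_{k=1}^n\theta_{||v|-k|}\le2\Sigma_n$. Lemma~\ref{lem:range} now yields
\begin{equation}\label{eq:reveal}
\frac1n\sum_{k=1}^n\delta^{(k)}_{x,r}\le C(r+1)^d\sum_{\rho\ge0}e^{-c\rho^{3/5}}(r+\rho+3)^d\,\frac{\Sigma_n}n\le C(r+1)^{2d}\,\frac{\Sigma_n}n.
\end{equation}

\medskip
3. Average the OSSS inequality over $k$, and use \eqref{eq:inf} and \eqref{eq:reveal}:
$$\theta_n(1-\theta_n)\le C\,\frac{\Sigma_n}n\sum_{\ell\ge3}e^{-c\ell^{3/5}}J_\ell.$$
Since $J_\ell\le(2n+2\ell+1)^d$, dominated convergence as $N\to\infty$ gives the same inequality on $\Z^d$. There, Lemma~\ref{lem:bridge} bounds the sum by $CJ_1$, because $3/5>1/2$. Finally $J_1\le-C\theta_n'$ by Lemma~\ref{lem:basic}(ii).
\hfill$\square$

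\section{Percolation properties of Eulerian percolation}

We now prove Theorem~\ref{thm:main}, one range at a time.

\subsection{The zone $p\le\pc$}

\begin{lemma}\label{lem:low}
For $d\ge2$ and $p\le\pc$, $\mu_p(\C)=0$.
\end{lemma}

\begin{proof}
In the coupling \eqref{eq:coupling}, $\eta\subset\omega$. The FK-Ising model has no infinite cluster at or below its critical point: see \cite[Theorem (6.17)]{Gri} for $d=2$, and \cite{ADS} for $d\ge3$.
\end{proof}

\subsection{The zone $\pc<p<1-\pc$}
For $d=2$, percolation in this range is part of \cite[Theorem 1.3]{GMM}. In higher dimension, we integrate Lemma~\ref{lem:diff} as in \cite{DRT}.

\begin{lemma}\label{lem:middle}
For $d\ge3$ and $\pc<p<1-\pc$, $\mu_p(\C)=1$.
\end{lemma}

\begin{proof}
By ergodicity, it is enough to rule out $\theta_n(0)\to0$. Assume that this holds. The functions $\theta_n$ are nonincreasing in $s$. So there is $n_0$ such that $\theta_n\le1/2$ on $[0,s_0]$ for $n\ge n_0$. For such $n$, Lemma~\ref{lem:diff} gives
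$$-\theta_n'\ge c\,n\,\theta_n/\Sigma_n.$$
Integrating over $[s_0/2,s_0]$, we obtain $\theta_n(s_0)\le\exp(-c'n/\Sigma_n(s_0/2))$. By Lemma~\ref{lem:xor}, this forces $\Sigma_n(s)\ge c''n/\log n$ for all $s\le s_0/2$ and all large $n$. For these $s$ and $n$,
$$-\frac d{ds}\sum_{k=n_0}^n\frac{\theta_k}k\ \ge\ c\sum_{k=n_0}^n\frac{\theta_k}{\Sigma_k}\ \ge\ c\log\frac{\Sigma_{n+1}}{\Sigma_{n_0}}\ \ge\ \frac c2\log n.$$
Integrating over $[0,s_0/2]$ gives $\sum_{k=n_0}^n\theta_k(0)/k\ge\frac14cs_0\log n$. This contradicts $\theta_k(0)\to0$.
\end{proof}

\subsection{The zone $p\ge1-\pc$}

\begin{lemma}\label{lem:high}
For $d\ge3$ and $p\ge1-\pc$, $\mu_p(\C)=1$.
\end{lemma}

\begin{proof}
By \eqref{eq:coupling}, the closed edges are dominated by the FK-Ising measure with edge parameter $2(1-p)$, hence by Bernoulli percolation with that parameter. So $\mu_p$ dominates Bernoulli percolation with parameter $2p-1$. Since $\beta_c(d)\le\beta_c(2)$,
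$$2p-1\ge1-2\pc(2)=\sqrt2-1>2\sin(\pi/18).$$
The last number is the bond percolation threshold of the triangular lattice \cite{Wie}. This lattice is the quotient of $\Z^3$ by the translation $(1,1,1)$, so its threshold is at least that of $\Z^3$ \cite{BS}, hence at least that of $\Z^d$.
\end{proof}

\begin{lemma}\label{lem:plane}
Let $d=2$. There are $C,c>0$ such that $\mu_p(\La_k\lr\infty)\ge1-Ce^{-ck}$ for all $k$ and all $p\ge1-\pc=1/\sqrt2$. In particular, $\mu_p(\C)=1$ for these $p$.
\end{lemma}

\begin{proof}
Let $z=(1-p)/p$, so that $z\le\sqrt2-1$. For a finite graph $G=(V,E)$ and $T\subset V$, set
$$Z_G(T)=\sum_{\eta\subset E:\,\partial\eta=T}z^{|\eta|}=2^{-|V|}\sum_{\sigma\in\{\pm1\}^V}\prod_{x\in T}\sigma_x\prod_{\{x,y\}\in E}(1+z\sigma_x\sigma_y).$$
The second expression shows that $Z_G(T)\le Z_G(\varnothing)$. In Eulerian percolation with parameter $1-p$ on $G$, a set of edges $F$ is entirely open with probability $z^{|F|}Z_{G\setminus F}(\partial F)/Z_G(\varnothing)\le z^{|F|}$. Passing to the limit and taking complements, we get
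\begin{equation}\label{eq:closed}
\mu_p(\text{all edges of $F$ are closed})\le(\sqrt2-1)^{|F|}.
\end{equation}

Call a dual edge \emph{blocking} if it crosses a closed edge. If $\La_k$ is not connected to infinity, it is surrounded by a blocking circuit. So for some $j\ge k$, a blocking path joins $(j+\frac12,\frac12)$ to distance $j$. Take a shortest such path.

This path has no chord, that is, no two non-consecutive vertices of it are adjacent. Indeed, a chord and a piece of the path would form a dual circuit. Since $\eta$ is even, this circuit crosses an even number of open edges. The chord would then be blocking too, and would shorten the path.

Encode a path by a word in the letters S, L, R (straight, left, right). A chordless path contains neither LL nor RR. The words with this property form an irreducible shift of finite type, whose growth rate is the largest root of $\lambda^2=2\lambda+1$, namely $1+\sqrt2$. A chordless path also avoids LSLSLS, since this word describes a path of seven steps with adjacent ends. Forbidding one more word strictly lowers the growth rate \cite[Corollary 4.4.9]{LM}. So there are at most $C\lambda^j$ chordless paths of length $j$ from a given vertex, for some $\lambda<1+\sqrt2$. By \eqref{eq:closed},
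$$1-\mu_p(\La_k\lr\infty)\le\sum_{j\ge k}C\big(\lambda(\sqrt2-1)\big)^j,$$
and $\lambda(\sqrt2-1)<1$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:current}]
The infinite-volume current is the limit of the sourceless currents in boxes. Its odd edges have law $\mu_p$, where $p/(1-p)=\tanh\beta$. Its trace is obtained by adding each other edge independently with probability $1-1/\cosh\beta$; see \cite{HKK}. Since $1-1/\cosh\beta\le\tanh\beta$, the coupling (C) shows that the trace lies stochastically between $\mu_p$ and $\phi$. If $\beta>\beta_c$, then $\mu_p$ percolates by Theorem~\ref{thm:main}. If $\beta\le\beta_c$, then $\phi$ does not percolate.
\end{proof}

\section{Monotonicity under the Eulerian condition}\label{sec:mono}

Stochastic monotonicity in $p$ would have given the case $p=1-\pc$ from smaller values of $p$, and it was conjectured for Eulerian graphs in \cite{GMM}. Klausen \cite{Kla} found finite graphs on which the loop $O(1)$ model is not monotone. We observe that monotonicity also fails on $\Z^2$ itself.

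\begin{lemma}
Let $d=2$, and let $O$ be the event that the four edges of a given plaquette are open. Then $\mu_p(O)>\mu_{\pc}(O)$ for $p<\pc$ close enough to $\pc$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{GMM}, $\mu_p$ is the law of the contours of the dual Ising model at $\beta=\frac12\log\frac{1-p}p$. Let $\sigma_0$ be the spin at the centre of the plaquette, and $\sigma_1,\dots,\sigma_4$ its neighbours. Flipping $\sigma_0$ gives
$$\mu_p(O)=e^{-8\beta}G(\beta),\qquad G(\beta)=\frac1{16}\Big\langle\prod_{i=1}^4(1+\sigma_0\sigma_i)\Big\rangle_\beta.$$
By Griffiths' inequalities, each term in the expansion of $G$ is nondecreasing in $\beta$. The term $\langle\sigma_0\sigma_1\rangle_\beta$ has infinite derivative at $\beta_c$, by the divergence of the specific heat \cite{Ons}. Hence $e^{-8\beta}G(\beta)$ has right derivative $+\infty$ at $\beta_c$.
\end{proof}

\end{document}
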